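\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\begin{document}

\title{Dissipative Realizations and the Schur Class of the Polydisc}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This note concerns the extent to which contractive holomorphic functions on the polydisc $\mathbb{D}^{n}$ can be viewed as transfer functions of linear systems that do not create energy. Building on Agler's theorem \cite{Ag90}, Kalyuzhniy-Verbovetzky showed that the transfer functions of his \emph{conservative} $n$D scattering systems are exactly the functions that vanish at the origin and satisfy von Neumann's inequality \cite{K00a}. When $n\leq2$, these are all the contractive functions that vanish at the origin \cite{An63}. When $n\geq3$, they are not \cite{Va74}. He also showed that for $n\geq3$ a \emph{dissipative} system need not have a conservative dilation \cite{K00b}, so that dissipative systems might supply the missing functions. Whether they do is his problem in the collection of Blondel and Megretski \cite{K04}: is every contractive holomorphic operator function on $\mathbb{D}^{n}$ that vanishes at the origin the transfer function of a dissipative $n$D scattering system? We know of no earlier answer. We shall show that the answer is negative for every $n\geq3$, already for scalar functions. It remains negative if the system may have any finite order. When $n\geq4$ it remains negative, for operator functions, even if the function may first be multiplied by an arbitrarily small constant.

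In the next section we describe the systems and settle the problem as it was posed, using the quadratic polynomial of Kaijser and Varopoulos (Proposition \ref{quadratic}). That argument is elementary, but it says nothing about higher orders or small multiples. In Section 3 we use the Poisson kernel of a contraction to find an obstruction that applies to both: near the point $(1,\dots,1)$, the transfer function of a dissipative system of any finite order satisfies von Neumann's inequality asymptotically (Theorem \ref{limits}). In Section 4 we deduce that a generic scalar function on the tridisc has no dissipative realization of any order, and we identify exactly which of its multiples have one (Theorem \ref{generic}). The answer involves the best constant in von Neumann's inequality. Whether such constants are finite for fixed $n\geq 3$ is an old question; see \cite{Pi01}, and see \cite{Ha25} for upper bounds that are powers of the logarithm of the degree. We need cases in which they are infinite, and since we know of no published source, Section 5 supplies examples with full proofs. Finally, in Section 6, we obtain functions, continuous on the closed polydisc, of which no nonzero multiple has a dissipative realization of any order. They are operator-valued for $n\geq4$ and scalar for $n\geq8$ (Theorem \ref{main}).

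\section{Preliminaries}

Throughout, $\mathcal{U}$, $\mathcal{Y}$ and $\mathcal{X}$ are separable Hilbert spaces. A holomorphic function $F:\mathbb{D}^{n}\to B(\mathcal{U},\mathcal{Y})$ is a \emph{Schur function} if $\Vert F\Vert_{\infty}\leq1$. By a \emph{strict tuple} we mean a commuting tuple $X=(X_{1},\dots,X_{n})$ of operators on a separable Hilbert space with $\Vert X_{i}\Vert<1$ for all $i$. If $F=\sum F_{\alpha}z^{\alpha}$ is holomorphic on $\mathbb{D}^{n}$, the series
\[
F(X):=\sum_{\alpha}F_{\alpha}\otimes X^{\alpha}
\]
converges absolutely, and $F\mapsto F(X)$ respects sums and products. If $\varphi$ is an automorphism of the disc, applied in each coordinate, then $\varphi(X)$ is a strict tuple and $F(\varphi(X))=(F\circ\varphi)(X)$. If a uniformly bounded sequence $F_{k}$ converges to $F$ pointwise in the weak operator topology, then so do the Taylor coefficients. Since $\sum\Vert X^{\alpha}\Vert<\infty$, it follows that $F_{k}(X)\to F(X)$ weakly.

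We write $\Vert F\Vert_{A}$ for the supremum of $\Vert F(X)\Vert$ over all strict tuples, and we call $F$ a \emph{Schur--Agler function} if $\Vert F\Vert_{A}\leq1$. If $F$ is a polynomial, then $\Vert F(T)\Vert\leq\Vert F\Vert_{A}$ for every commuting tuple $T$ of contractions.

\begin{definition}
A \emph{dissipative system of order at most} $m$ is a polynomial without constant term,
\[
G(z)=\sum_{1\leq|\alpha|\leq m}G_{\alpha}z^{\alpha}=\left[\begin{array}{cc}A(z)&B(z)\\C(z)&D(z)\end{array}\right]:\mathcal{X}\oplus\mathcal{U}\to\mathcal{X}\oplus\mathcal{Y},
\]
such that $\Vert G(\zeta)\Vert\leq1$ for all $\zeta\in\mathbb{T}^{n}$. Its \emph{transfer function} is
\[
\theta(z)=D(z)+C(z)(I-A(z))^{-1}B(z),\qquad z\in\mathbb{D}^{n}.
\]
We write $\mathcal{D}_{m}$ for the class of all such transfer functions, and $\mathcal{D}_{\infty}$ for $\bigcup_{m}\mathcal{D}_{m}$.
\end{definition}

The polynomial $G$ encodes the recursion
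\[
x(k)\oplus y(k)=\sum_{\alpha}G_{\alpha}\bigl(x(k-\alpha)\oplus u(k-\alpha)\bigr),\qquad k\in\mathbb{Z}^{n}.
\]
The systems of \cite{K00a,K04} are those with $m=1$, and they are called conservative when every $G(\zeta)$ is unitary. The maximum principle and Schwarz's lemma give
\begin{equation}
\Vert G(z)\Vert\leq\max_{i}|z_{i}|,\qquad z\in\overline{\mathbb{D}}^{n},\label{schwarz}
\end{equation}
so $(I-A)^{-1}$ and $\theta$ are holomorphic on $\mathbb{D}^{n}$, and $\theta(0)=0$.

\begin{remark}\label{known}
We shall use the following theorem from \cite{K00a}: every Schur--Agler function that vanishes at the origin belongs to $\mathcal{D}_{1}$. Note, too, that every Schur polynomial that vanishes at the origin belongs to $\mathcal{D}_{\infty}$, with $\mathcal{X}=0$. Thus $\mathcal{D}_{\infty}$ is a large class, and it contains all the usual counterexamples to von Neumann's inequality.
\end{remark}

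\begin{lemma}\label{feedback}
Let $\theta$ be the transfer function of $G$, and let $X$ be a strict tuple. If $\Vert G(X)\Vert\leq1$, then $\Vert\theta(X)\Vert\leq1$. In particular, $\theta$ is a Schur function.
\end{lemma}

\begin{proof}
Since $(I-A)^{-1}$ is holomorphic on $\mathbb{D}^{n}$, the operator $I-A(X)$ is invertible. Given $u$, put $x=(I-A(X))^{-1}B(X)u$. Then $G(X)(x\oplus u)=x\oplus\theta(X)u$, and so $\Vert\theta(X)u\Vert\leq\Vert u\Vert$.
\end{proof}

Our first example is the polynomial
\[
p_{0}(z)=z_{1}^{2}+z_{2}^{2}+z_{3}^{2}-2z_{1}z_{2}-2z_{2}z_{3}-2z_{3}z_{1}.
\]
Kaijser and Varopoulos showed that $\Vert p_{0}\Vert_{\infty}=5<\Vert p_{0}\Vert_{A}$ \cite[Addendum]{Va74}. The number $6$ below appears in Holbrook's sharpening of their example \cite{Ho01}.

\begin{proposition}\label{quadratic}
Let $n\geq3$ and $c\in\mathbb{C}$. Then $cp_{0}\in\mathcal{D}_{1}$ if and only if $|c|\leq1/6$. In particular, the Schur function $p_{0}/5$ is not the transfer function of a dissipative $n$D scattering system.
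\end{proposition}

\begin{proof}
Setting the remaining variables equal to zero, we may assume that $n=3$. We have $p_{0}(z)=z^{\intercal}Mz$, where $M=2I-J$ and $J$ is the matrix of ones. If $cp_{0}$ is the transfer function of a system of order one, then comparison of the quadratic terms gives $cp_{0}(z)=C(z)B(z)$. By polarization,
\[
c\,z^{\intercal}Mw=\tfrac{1}{2}\bigl(C(z)B(w)+C(w)B(z)\bigr).
\]
The right side has modulus at most one for $z,w\in\mathbb{T}^{3}$. For $z=(1,e^{2\pi i/3},e^{4\pi i/3})$ and $w=\overline{z}$, the left side is $6c$. Conversely, suppose that $|c|\leq1/6$. Since $\Vert M\Vert=2$, we may take $\mathcal{X}=\mathbb{C}^{3}$, $A=0$, $D=0$, $B(z)=\sqrt{3}\,cMz$ and $C(z)=z^{\intercal}/\sqrt{3}$.
\end{proof}

\section{The Poisson Kernel and Boundary Limits}

Let $R$ be an operator on a Hilbert space $H$ with $\Vert R\Vert<1$, and let $S$ be the shift on the Hardy space $H^{2}$. The \emph{Poisson kernel} of $R$ is the map
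\[
K:H\to H^{2}\otimes H,\qquad Kh=\sum_{k\geq0}z^{k}\otimes(I-RR^{*})^{1/2}R^{*k}h.
\]
The series for $\Vert Kh\Vert^{2}$ telescopes to $\Vert h\Vert^{2}$, and $(S^{*}\otimes I)K=KR^{*}$. Hence $R^{k}=K^{*}(S^{k}\otimes I)K$ for all $k\geq0$. This is the classical case of the reproducing formulas in \cite{Po99} and \cite{MS09}. It shows that
\begin{equation}
\Vert P(R)\Vert\leq\Vert P\Vert_{\infty}\label{poisson}
\end{equation}
for every operator-valued polynomial $P$ in one variable. By continuity, (\ref{poisson}) holds for every contraction $R$.

For three commuting contractions there is no such formula. However, a tuple close to the identity can be written as an average of $n$ tuples, each of which differs from the identity in only one coordinate, and (\ref{poisson}) can be applied to each of these. Averaging over coordinates in this way is a familiar device in the dilation theory of matrix convex sets; see \cite{DDSS17}. For polynomials of higher degree it produces an error of second order.

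\begin{lemma}\label{average}
Let $G$ be a dissipative system of order at most $m$. Let $R_{1},\dots,R_{n}$ be commuting contractions with $\Vert I-R_{i}\Vert\leq\epsilon\leq1$, and put $T_{i}=I-\frac{1}{n}(I-R_{i})$. Then
\[
\Vert G(rT)\Vert\leq r(1+\kappa\epsilon^{2}),\qquad0<r\leq1,
\]
where $\kappa=2^{m+1}\binom{m+n}{n}$.
\end{lemma}

\begin{proof}
By (\ref{schwarz}), $Q(z):=r^{-1}G(rz)$ is a Schur polynomial of degree at most $m$. If $\max|z_{i}|\leq2$, the polynomial $\lambda\mapsto\lambda^{m}Q(z/2\lambda)$ is contractive on the unit circle, and evaluation at $\lambda=1/2$ gives $\Vert Q(z)\Vert\leq2^{m}$. So if we write
\[
Q(1-w_{1},\dots,1-w_{n})=\sum_{|\beta|\leq m}Q_{\beta}w^{\beta},
\]
Cauchy's estimates yield $\Vert Q_{\beta}\Vert\leq2^{m}$. Put $V_{i}=I-R_{i}$, and let $\mathbf{e}_{1},\dots,\mathbf{e}_{n}$ be the standard basis of $\mathbb{Z}^{n}$. Then
\begin{align*}
Q(T)&=\sum_{|\beta|\leq m}n^{-|\beta|}Q_{\beta}\otimes V^{\beta},\\
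\frac{1}{n}\sum_{i=1}^{n}Q(I,\dots,R_{i},\dots,I)&=Q_{0}\otimes I+\frac{1}{n}\sum_{i=1}^{n}\sum_{k=1}^{m}Q_{k\mathbf{e}_{i}}\otimes V_{i}^{k}.
\end{align*}
The second operator is a contraction, by (\ref{poisson}). The terms of degree at most one in the two expansions agree. In each expansion, the remaining terms have total norm at most $2^{m}\binom{m+n}{n}\epsilon^{2}$. Thus $\Vert Q(T)\Vert\leq1+\kappa\epsilon^{2}$.
\end{proof}

For $t>0$, let $\varphi_{t}$ be the automorphism of the disc defined by
\[
\frac{1-\varphi_{t}(z)}{1+\varphi_{t}(z)}=t\,\frac{1-z}{1+z}.
\]
Then $\varphi_{t}^{-1}=\varphi_{1/t}$, and $\varphi_{t}\to1$ locally uniformly as $t\to0$. We let $\varphi_{t}$ act on tuples coordinatewise.

\begin{proposition}\label{localize}
For every strict tuple $X$ and every $m$ there is a number $t_{0}(X,m)>0$ such that
\[
\Vert\theta(\varphi_{t}(X))\Vert\leq1
\]
for all $\theta\in\mathcal{D}_{m}$ and all $0<t<t_{0}(X,m)$.
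\end{proposition}

\begin{proof}
Put $E_{i}=(I-X_{i})(I+X_{i})^{-1}$. Then
\[
E_{i}+E_{i}^{*}=2(I+X_{i}^{*})^{-1}(I-X_{i}^{*}X_{i})(I+X_{i})^{-1}\geq\delta I
\]
for some $\delta>0$, and
\[
\varphi_{t}(X_{i})=(I-tE_{i})(I+tE_{i})^{-1}=I-2tE_{i}+O(t^{2}).
\]
Here and below, the implied constants depend only on $X$. Let $r=1-t^{3/2}$ and define
\[
R_{i}=I-n\bigl(I-r^{-1}\varphi_{t}(X_{i})\bigr)=I-2ntE_{i}+O(t^{3/2}).
\]
These operators commute, and $R_{i}^{*}R_{i}=I-2nt(E_{i}+E_{i}^{*})+O(t^{3/2})$. So they are contractions when $t$ is small. Lemma \ref{average} applies with $\epsilon=O(t)$, and in its notation $rT=\varphi_{t}(X)$. For every dissipative $G$ of order at most $m$ we obtain
\[
\Vert G(\varphi_{t}(X))\Vert\leq(1-t^{3/2})(1+\kappa\,O(t^{2})).
\]
The right side does not depend on $G$, and it is at most one for small $t$. Now apply Lemma \ref{feedback}.
\end{proof}

The following theorem is the obstruction described in the introduction.

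\begin{theorem}\label{limits}
Let $\theta\in\mathcal{D}_{\infty}$. If $t_{k}\to0$ and $\theta\circ\varphi_{t_{k}}\to F$ pointwise in the weak operator topology, then $F$ is a Schur--Agler function.
\end{theorem}

\begin{proof}
If $X$ is a strict tuple, then $F(X)$ is the weak limit of the operators $\theta(\varphi_{t_{k}}(X))$. By Proposition \ref{localize}, these are contractions for large $k$.
\end{proof}

\section{Generic Schur Functions}

Let $\mathcal{S}$ be the set of scalar Schur functions on $\mathbb{D}^{n}$, and let $\mathcal{S}_{0}$ consist of those that vanish at the origin. Both are compact for a metric $d$ that induces locally uniform convergence. Put
\[
C_{n}=\sup\{\Vert F\Vert_{A}:F\in\mathcal{S}\}\in[1,\infty].
\]
The polynomial $p_{0}$ shows that $C_{n}>1$ for $n\geq3$. We combine Theorem \ref{limits} with the existence of functions that are universal in the sense of Heins \cite{He55}.

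\begin{theorem}\label{generic}
There is a dense $G_{\delta}$ set of functions $\theta\in\mathcal{S}_{0}$ for which the following assertions about $c\in\mathbb{C}$ are equivalent.
\begin{enumerate}
\item[(1)] $c\theta\in\mathcal{D}_{1}$.
\item[(2)] $c\theta\in\mathcal{D}_{\infty}$.
\item[(3)] $|c|\leq1/C_{n}$.
\end{enumerate}
In particular, if $n\geq3$, then $\mathcal{S}_{0}\cap\mathcal{D}_{\infty}$ is of the first category in $\mathcal{S}_{0}$.
\end{theorem}

\begin{proof}
For every $\theta\in\mathcal{S}_{0}$, (3) implies (1) by Remark \ref{known}, and (1) implies (2). For $F\in\mathcal{S}$ and $k\geq1$, let $O(F,k)$ be the set of all $\theta\in\mathcal{S}_{0}$ such that $d(\theta\circ\varphi_{t},F)<1/k$ for some $t<1/k$. This set is open, and we claim that it is dense.

Fix $\theta\in\mathcal{S}_{0}$. For $0<s<1$, let $g_{s}(z)=((1-z_{1})/2)^{s}$. Since $|g_{s}|\leq1$ and $|\arg g_{s}|\leq\pi s/2$, we have $|g_{s}|+|1-g_{s}|\leq1+2s$. Therefore
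\[
\psi_{s,t}=\frac{g_{s}\theta+(1-g_{s})\,z_{1}\,(F\circ\varphi_{1/t})}{1+2s}
\]
belongs to $\mathcal{S}_{0}$. As $s\to0$, $g_{s}\to1$ locally uniformly, so $\psi_{s,t}\to\theta$ in $\mathcal{S}_{0}$, uniformly in $t$. If $s$ is fixed and $t\to0$, then $g_{s}\circ\varphi_{t}\to0$ and $\varphi_{t}(z_{1})\to1$, so $\psi_{s,t}\circ\varphi_{t}\to F/(1+2s)$. Choosing first $s$ and then $t$ proves the claim.

Now intersect the sets $O(F,k)$ over all $k$ and over all $F$ in a countable dense subset of $\mathcal{S}$. By Baire's theorem, the result is a dense $G_{\delta}$. If $\theta$ belongs to it, then every $F\in\mathcal{S}$ is the limit of $\theta\circ\varphi_{t_{k}}$ for some sequence $t_{k}\to0$. If (2) holds for such a $\theta$, Theorem \ref{limits} gives $\Vert cF\Vert_{A}\leq1$ for all $F\in\mathcal{S}$, which is (3).
\end{proof}

\section{Weighted Shifts}

To rule out all nonzero multiples of a function, we need polynomials in a fixed number of variables for which $\Vert F\Vert_{A}/\Vert F\Vert_{\infty}$ is arbitrarily large. We obtain them from truncated shifts on $\mathbb{Z}^{n}$ with unimodular weights. The principle goes back to Parrott \cite{Pa70}: the weights are constrained around the squares that survive the truncation, but not around longer cycles. We order $\mathbb{Z}^{n}$ coordinatewise.

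\begin{lemma}\label{shifts}
Let $P$ and $L$ be finite subsets of $\mathbb{Z}^{n}$ such that each point of $P$ lies below a point of $L$ and each point of $L$ lies above a point of $P$. Suppose that a number $W(y,x)\in\mathbb{T}$ is given whenever $x\in P$, $y\in L$ and $x\leq y$, and that
\begin{equation}
W(y,x)W(y',x')=W(y,x')W(y',x)\label{flat}
\end{equation}
whenever all four terms are defined. Then there are a finite set $\Omega\supseteq P\cup L$ in $\mathbb{Z}^{n}$, commuting contractions $T_{1},\dots,T_{n}$ on $\ell^{2}(\Omega)$, and unimodular multiples $e_{x}$ of $\delta_{x}$ and $f_{y}$ of $\delta_{y}$, such that
\[
T^{y-x}e_{x}=W(y,x)f_{y}\qquad(x\in P,\ y\in L,\ x\leq y).
\]
Further, $T^{\alpha}\delta_{v}$ is a multiple of $\delta_{v+\alpha}$ if $v+\alpha\in\Omega$, and is zero otherwise.
\end{lemma}

\begin{proof}
For $v\in\mathbb{Z}^{n}$, put $P_{v}=\{x\in P:x\leq v\}$ and $L_{v}=\{y\in L:v\leq y\}$. Let $\Omega$ be the set of all $v$ for which both sets are nonempty. Then $\Omega$ is finite, it contains $P\cup L$, and it contains every lattice point that lies between two of its points. By (\ref{flat}), for each $v\in\Omega$ there are unimodular functions $a_{v}$ on $P_{v}$ and $b_{v}$ on $L_{v}$ such that
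\[
W(y,x)=b_{v}(y)a_{v}(x),\qquad x\in P_{v},\ y\in L_{v}.
\]
If $v\leq w$ in $\Omega$, $x\in P_{v}$ and $y\in L_{w}$, then
\[
c(w,v):=\frac{a_{w}(x)}{a_{v}(x)}=\frac{b_{v}(y)}{b_{w}(y)}.
\]
So this number depends on neither $x$ nor $y$, and $c(w',w)c(w,v)=c(w',v)$ when $v\leq w\leq w'$.

Define $T_{i}\delta_{v}=c(v+\mathbf{e}_{i},v)\delta_{v+\mathbf{e}_{i}}$ if $v+\mathbf{e}_{i}\in\Omega$, and $T_{i}\delta_{v}=0$ otherwise. These operators are partial isometries. Any product of them with multidegree $\alpha$ sends $\delta_{v}$ to $c(v+\alpha,v)\delta_{v+\alpha}$ if $v+\alpha\in\Omega$, because then all the intermediate points lie in $\Omega$. Otherwise it sends $\delta_{v}$ to zero. In particular, the $T_{i}$ commute. Finally, put $e_{x}=a_{x}(x)\delta_{x}$ and $f_{y}=\overline{b_{y}(y)}\delta_{y}$. Then $T^{y-x}e_{x}=a_{y}(x)\delta_{y}=W(y,x)f_{y}$.
\end{proof}

Equation (\ref{flat}) holds for every $W$ if no two points of $P$ have two common upper bounds in $L$. In four variables this can happen even though each point is comparable with many others. The corresponding fact about points and rectangles in the plane is known in incidence geometry \cite{BCSTT21}. We use the digit reversal of van der Corput to produce an example.

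\begin{proposition}\label{four}
For every integer $q\geq2$ there is a nonzero square matrix polynomial $F$ in four variables with $\Vert F\Vert_{A}\geq2^{-1/2}q^{1/4}\Vert F\Vert_{\infty}$.
\end{proposition}

\begin{proof}
Consider the points $u\in\{0,\dots,q-1\}^{q}$. A \emph{line in direction} $j$ is obtained by fixing all the coordinates except $u_{j}$. There are $q^{q}$ points and $q^{q}$ lines. Put
\[
s(u)=\sum_{k=1}^{q}u_{k}q^{q-k},\qquad s'(u)=\sum_{k=1}^{q}u_{k}q^{k-1}.
\]
Let $\ell$ be a line in direction $j$. The points that agree with $\ell$ in the coordinates before $j$ are those for which $s(u)$ lies in a certain integer interval $[a,b]$. The points that agree with $\ell$ in the coordinates after $j$ are those for which $s'(u)$ lies in a certain integer interval $[a',b']$. Thus, if we set
\[
x_{u}=(s(u),-s(u),s'(u),-s'(u)),\qquad y_{\ell}=(b,-a,b',-a'),
\]
then $x_{u}\leq y_{\ell}$ if and only if $u\in\ell$. The maps $u\mapsto x_{u}$ and $\ell\mapsto y_{\ell}$ are injective. Two distinct points lie on at most one line, so (\ref{flat}) imposes no condition.

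Let $\omega=e^{2\pi i/q}$, and define a matrix $N$ by
\[
N(\ell,u)=\omega^{u_{j}(u_{1}+\cdots+u_{j-1})}
\]
if $u\in\ell$ and $\ell$ has direction $j$, and $N(\ell,u)=0$ if $u\notin\ell$. Divide $NN^{*}$ into blocks according to direction. The diagonal blocks are $qI$. For $j<k$, the $(j,k)$ block is a direct sum of $q\times q$ matrices, one for each plane in which only $u_{j}$ and $u_{k}$ vary. Such a matrix has rows indexed by $u_{k}$, columns indexed by $u_{j}$, and entries
\[
\omega^{c_{1}u_{j}}\,\omega^{-c_{2}u_{k}}\,\omega^{-u_{j}u_{k}},
\]
where $c_{1}$ and $c_{2}$ are constant on the plane. It is $\sqrt{q}$ times a unitary. Hence $\Vert N\Vert^{2}\leq q+(q-1)\sqrt{q}\leq2q^{3/2}$.

Let $F(z)$ have the entry $\overline{N(\ell,u)}z^{y_{\ell}-x_{u}}$ when $u\in\ell$, and zero elsewhere. On $\mathbb{T}^{4}$ this is $\overline{N}$ multiplied on both sides by diagonal unitaries, so $\Vert F\Vert_{\infty}\leq\sqrt{2}\,q^{3/4}$. On the other hand, Lemma \ref{shifts} with $W(y_{\ell},x_{u})=N(\ell,u)$ gives commuting contractions for which
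\[
F(T)\sum_{u}\delta_{u}\otimes e_{x_{u}}=q\sum_{\ell}\delta_{\ell}\otimes f_{y_{\ell}}.
\]
Thus $\Vert F\Vert_{A}\geq q$.
\end{proof}

A scalar polynomial requires a configuration that is nearly invariant under translations. We use the lattice of integers of a totally real number field, as is done in discrepancy theory \cite{Sk94}, and we choose the coefficients by the method of Salem and Zygmund \cite{Ka85}.

\begin{proposition}\label{eight}
There are scalar polynomials $p$ in eight variables for which $\Vert p\Vert_{A}/\Vert p\Vert_{\infty}$ is arbitrarily large.
\end{proposition}

\begin{proof}
Let $\mathcal{O}$ be the ring of integers of $\mathbb{Q}(\sqrt{2},\sqrt{3})$, and let $\sigma_{1},\dots,\sigma_{4}$ be its real embeddings. Fix a $\mathbb{Z}$-basis of $\mathcal{O}$. By Dirichlet's theorem, the vectors $(\log|\sigma_{i}(\varepsilon)|)_{i}$, with $\varepsilon$ a unit, form a lattice of rank three in the hyperplane where the coordinates sum to zero. Raise three fundamental units to a large even power. We obtain totally positive units $\varepsilon_{1},\varepsilon_{2},\varepsilon_{3}$ such that $\varepsilon_{1}^{a_{1}}\varepsilon_{2}^{a_{2}}\varepsilon_{3}^{a_{3}}$ has a conjugate at least $2$ for every nonzero $a\in\mathbb{Z}^{3}$. Given an integer $l\geq1$, put $\rho=2^{l}$, $q=\rho^{6}$, and
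\[
\mathcal{E}=\{(\varepsilon_{1}^{a_{1}}\varepsilon_{2}^{a_{2}}\varepsilon_{3}^{a_{3}})^{25l}:0\leq a_{1},a_{2},a_{3}<\rho\}.
\]
Then $|\mathcal{E}|=\rho^{3}$. If $\varepsilon\neq\varepsilon'$ in $\mathcal{E}$ and $0\neq v\in\mathcal{O}$, then
\begin{equation}
|\sigma_{i}(v)|>q\min\{\sigma_{i}(\varepsilon),\sigma_{i}(\varepsilon')\}\quad\text{for some }i.\label{separate}
\end{equation}
Indeed, there is a $j$ with $\sigma_{j}(\varepsilon/\varepsilon')\geq2^{25l}>q^{4}$, and $\prod_{i}\sigma_{i}(\varepsilon)=1$. If (\ref{separate}) failed, the norm of $v$ would be a nonzero integer of modulus at most $q^{4}\sigma_{j}(\varepsilon'/\varepsilon)<1$.

We first choose numbers $\eta_{\varepsilon}\in\mathbb{T}$ such that, for every character $\chi$ of the additive group $\mathcal{O}$,
\begin{equation}
\Sigma(\chi):=\sum_{\varepsilon\in\mathcal{E}}\left|\frac{1+\eta_{\varepsilon}\chi(\varepsilon)}{2}\right|^{q}\leq c_{0}\rho l,\label{small}
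\end{equation}
where $c_{0}$ does not depend on $l$. Take the $\eta_{\varepsilon}$ independent and uniformly distributed. For fixed $\chi$, each summand lies in $[0,1]$ and has mean $2^{-q}\binom{q}{q/2}\leq q^{-1/2}=\rho^{-3}$. Since $e^{s}\leq1+2s$ on $[0,1]$, the mean of $e^{\Sigma(\chi)}$ is at most $e^{2}$. Use the basis to parametrize the characters by angles in $[0,2\pi]^{4}$. Let $h$ be the largest $\ell^{1}$-norm of the coordinate vector of an element of $\mathcal{E}$. Coordinates are fixed linear functions of the conjugates, so $\log h=O(\rho l)$. With respect to the maximum norm on the angles, $\Sigma$ is Lipschitz with constant $\Lambda=\rho^{3}qh$. Take a $1/\Lambda$-net with at most $(7\Lambda)^{4}$ points. For some choice of the $\eta_{\varepsilon}$, the sum of $e^{\Sigma}$ over the net is at most $e^{2}(7\Lambda)^{4}$. For that choice, $\Sigma\leq3+4\log(7\Lambda)$ everywhere, which proves (\ref{small}).

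Next, let $\Phi\subset\mathcal{O}$ be a coordinate cube so large that
\[
\Phi^{+}=\{w+a\varepsilon:w\in\Phi,\ \varepsilon\in\mathcal{E},\ a=0,1,\dots,q\}
\]
has at most $2|\Phi|$ elements. For a large integer $k$, let $\tau_{i}:\mathcal{O}\to\mathbb{Z}$ be the additive map that equals $\lfloor k\sigma_{i}\rfloor$ on the basis, and put $\tau=(\tau_{1},\dots,\tau_{4})$. Since $\tau_{i}/k\to\sigma_{i}$ pointwise, we can fix $k$ so that
\begin{enumerate}
\item[(a)] $\tau$ is injective on $\Phi^{+}$ and on $\mathcal{E}$, and $\tau_{i}(\varepsilon)>0$ for all $i$ and all $\varepsilon\in\mathcal{E}$;
\item[(b)] (\ref{separate}) holds with $\tau_{i}$ in place of $\sigma_{i}$, for all nonzero $v\in\Phi^{+}-\Phi^{+}$ and all $\varepsilon\neq\varepsilon'$ in $\mathcal{E}$.
\end{enumerate}
For $z,z'\in\mathbb{C}^{4}$, define
\[
p(z,z')=\sum_{\varepsilon\in\mathcal{E}}\left(\frac{z^{\tau(\varepsilon)}+\eta_{\varepsilon}(z')^{\tau(\varepsilon)}}{2}\right)^{q}.
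\]
If $z,z'\in\mathbb{T}^{4}$, then $u\mapsto(z')^{\tau(u)}z^{-\tau(u)}$ is a character of $\mathcal{O}$. So $\Vert p\Vert_{\infty}\leq c_{0}\rho l$, by (\ref{small}).

To bound $\Vert p\Vert_{A}$ from below, consider the points of $\mathbb{Z}^{8}$ given by
\[
x_{u}=(\tau(u),-\tau(u)),\qquad y_{w,\varepsilon}=(\tau(w)+q\tau(\varepsilon),-\tau(w)),
\]
where $u\in\Phi^{+}$, $w\in\Phi$ and $\varepsilon\in\mathcal{E}$. By (a), distinct indices give distinct points. We have $x_{u}\leq y_{w,\varepsilon}$ exactly when $0\leq\tau_{i}(u-w)\leq q\tau_{i}(\varepsilon)$ for all $i$. In particular, this holds for $u=w+a\varepsilon$ with $0\leq a\leq q$. By (b), if two distinct points $x_{u}$ and $x_{u'}$ lie below both $y_{w,\varepsilon}$ and $y_{w',\varepsilon'}$, then $\varepsilon=\varepsilon'$. Choose characters $\chi_{\varepsilon}$ of $\mathcal{O}$ with $\chi_{\varepsilon}(\varepsilon)=\overline{\eta_{\varepsilon}}$. It follows that
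\[
W(y_{w,\varepsilon},x_{u})=\chi_{\varepsilon}(u-w)
\]
satisfies (\ref{flat}). Let $T$ be the tuple given by Lemma \ref{shifts}, and put $\xi=\sum_{u\in\Phi^{+}}e_{x_{u}}$.

The exponents that occur in $p$ are $\gamma=((q-a)\tau(\varepsilon'),a\tau(\varepsilon'))$, with $\varepsilon'\in\mathcal{E}$ and $0\leq a\leq q$. Suppose that $x_{u}+\gamma=y_{w,\varepsilon}$. Adding the two halves of this equation gives $\varepsilon'=\varepsilon$, and the second half then gives $u=w+a\varepsilon$. Consequently,
\[
\langle p(T)\xi,f_{y_{w,\varepsilon}}\rangle=\sum_{a=0}^{q}2^{-q}\binom{q}{a}\eta_{\varepsilon}^{a}\,\chi_{\varepsilon}(a\varepsilon)=1.
\]
Bessel's inequality yields $\Vert p(T)\xi\Vert^{2}\geq\rho^{3}|\Phi|$, while $\Vert\xi\Vert^{2}\leq2|\Phi|$. Thus
\[
\frac{\Vert p\Vert_{A}}{\Vert p\Vert_{\infty}}\geq\frac{\rho^{3/2}}{\sqrt{2}\,c_{0}\rho l}=\frac{2^{l/2}}{\sqrt{2}\,c_{0}l},
\]
and this tends to infinity with $l$.
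\end{proof}

\section{Scalar Multiples}

Our last goal is to show that attenuating a function does not make it realizable, even when the function is continuous up to the boundary. Let $\mathcal{B}$ be either $\mathbb{C}$ or the algebra $\mathcal{K}$ of compact operators on $\ell^{2}$. We write $\mathcal{A}_{0}(\mathcal{B})$ for the Banach space of norm-continuous functions from $\overline{\mathbb{D}}^{n}$ to $\mathcal{B}$ that are holomorphic on $\mathbb{D}^{n}$ and vanish at the origin. The boundary limits of such a function in the sense of Theorem \ref{limits} are constant, so we use Proposition \ref{localize} directly.

\begin{theorem}\label{main}
Suppose that $n\geq4$ and $\mathcal{B}=\mathcal{K}$, or that $n\geq8$ and $\mathcal{B}=\mathbb{C}$. Then there is a dense $G_{\delta}$ set of functions $\theta\in\mathcal{A}_{0}(\mathcal{B})$ such that no nonzero multiple of $\theta$ is the transfer function of a dissipative system of finite order.
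\end{theorem}

\begin{proof}
Fix $m$, and for $\theta\in\mathcal{A}_{0}(\mathcal{B})$ put
\[
\nu_{m}(\theta)=\sup\{\Vert\theta(\varphi_{t}(X))\Vert:X\text{ a strict tuple},\ 0<t<t_{0}(X,m)\}.
\]
This is a supremum of continuous seminorms. We claim that it is unbounded on the unit ball.

Let $b>0$. By Proposition \ref{four} or Proposition \ref{eight}, there are a $\mathcal{B}$-valued Schur polynomial $F$ and a strict tuple $X$ with $\Vert F(X)\Vert>b$. (Matrices are regarded as compact operators, and any extra coordinates of $X$ are taken to be zero.) The function $\theta_{t}(z)=z_{1}F(\varphi_{1/t}(z))$ lies in the unit ball of $\mathcal{A}_{0}(\mathcal{B})$, and
\[
\theta_{t}(\varphi_{t}(X))=(I\otimes\varphi_{t}(X_{1}))F(X)\longrightarrow F(X)
\]
in norm as $t\to0$. So $\nu_{m}(\theta_{t})>b$ for small $t$, which proves the claim.

By the Banach--Steinhaus theorem, $\nu_{m}=\infty$ on a dense $G_{\delta}$ subset of $\mathcal{A}_{0}(\mathcal{B})$. The intersection of these sets over all $m$ is again a dense $G_{\delta}$. On the other hand, if $c\neq0$ and $c\theta\in\mathcal{D}_{m}$, then $\nu_{m}(\theta)\leq1/|c|$ by Proposition \ref{localize}. So every function in the intersection has the required property.
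\end{proof}

\begin{remark}
Proposition \ref{quadratic} and Theorem \ref{generic} answer the question of \cite{K04}, and its analogue for systems of finite order, for every $n\geq3$. The stronger conclusion about multiples is proved here only in the ranges stated in Theorem \ref{main}. We do not decide it for operator functions of three variables, or for scalar functions when $3\leq n\leq7$. By Remark \ref{known} and the proof just given, it holds in any of those cases exactly when the corresponding constant in von Neumann's inequality is infinite.
\end{remark}

\end{document}
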